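\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmnn}{Theorem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Sh}{\mathrm{Sh}}

\begin{document}

\title{The Archimedean Arithmetic Siegel--Weil Formula in Arbitrary Signature and Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Kudla's arithmetic Siegel--Weil conjecture \cite{K1,K2} expresses heights of special cycles through derivatives of Siegel Eisenstein series. Its archimedean part is an identity between integrals of Green currents and derivatives of Whittaker functions. In maximal codimension this identity was proved by Kudla \cite{K1} for $O(1,2)$, by Liu \cite{L1} for $U(p,1)$, and by Bruinier and Yang \cite{BY} for $O(p,2)$. Garcia and Sankaran \cite{GS} proved it for $U(p,1)$ and $O(p,2)$ in every codimension.

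These results leave two problems open. The first is the case of $U(p,q)$ with $q\geq2$, where special cycles are not intersections of special divisors. Green currents exist there \cite{GS,FH}, but the formula of \cite{GS} assumes $q=1$. The second is the case of cycles with coefficients in a local system, in the sense of Funke and Millson \cite{FM}. Liu \cite{L2} recently treated these on Shimura curves, as the archimedean input for his Gross--Zagier formula in higher weight \cite{L3}. We know of no such result in higher dimension.

We solve both problems for all nonsingular Fourier coefficients. Let $V$ be a Hermitian space of signature $(p,q)$, or a quadratic space of signature $(p,2)$, in which case we put $q=1$. Let $D$ be its symmetric space, and let $c_k$ be the Chern forms of the tautological bundle of rank $q$ on $D$. Divide a tuple $x\in V^r$ into blocks. Each block defines a special cycle with traceless tensor coefficients. An invariant pairing of these coefficients is described by a pluriharmonic polynomial $Q$ in the Gram matrix $T$ of $x$. We construct Green currents for these cycles and prove the following (Theorem \ref{main}).

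\begin{thmnn}
Assume that $rq\leq pq+1$ and $\det T\neq0$. Let $\Gamma$ be a torsion-free cocompact lattice in the stabilizer of $x$, and let $c$ be any invariant form of degree $2(pq+1-rq)$ on $D$. Denote by $\Ht_\Gamma(x,Q,y)$ the integral over $\Gamma\backslash D$ of $c$ times the star product of the Green currents, paired by $Q$. Then for block diagonal $\tau$ with imaginary part $y$,
\[
\Ht_\Gamma(x,Q,y)\,e^{2\pi i\tr T\tau}=\vol\big(\Gamma,c_q^{r-1}c_{q-1}c\big)\cdot Q\Big(\frac{1}{2\pi i}\frac{\partial}{\partial\tau}\Big)W_T'(\tau,0).
\]
Here $W_T'$ is the derivative of the normalized Whittaker function \eqref{Wdef} at the Siegel--Weil point, and $\vol$ is the covolume defined in \eqref{voldef}.
\end{thmnn}

The signature of $T$, the number of cycles, and their weights are arbitrary. Summing over $x$ gives a global statement (Theorem \ref{global}).

\begin{thmnn}
Consider a Shimura variety of type $U(p,q)$ or $O(p,2)$, attached to a space over a totally real field other than $\mathbb{Q}$ which is indefinite at a single place $v_0$. Up to an explicit constant, the archimedean height of nonsingular index $T$ is the contribution of $v_0$ to the $T$th Fourier coefficient of $Q\big(\frac{1}{2\pi i}\frac{\partial}{\partial\tau}\big)E'(\tau,0)$, where $E$ is a Siegel Eisenstein series. If $T$ is not positive definite at $v_0$, this contribution is the entire coefficient.
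\end{thmnn}

We do not treat singular $T$, or intersections at the finite places.

\medskip

As in \cite{GS} and \cite{L2}, we compare the derivatives of the two sides in $y$, and then their limits at infinity. Three observations make this possible in general. First, the substitution $f(x)\mapsto e^{(x,w)}f(x-w/4\pi)$ turns the Mathai--Quillen Thom form and its transgression into generating series for all weights, and it respects Hodge types. Second, Wick's formula evaluates the relevant Gaussian integral uniformly in $q$. Third, raising operators on $V^r$ can be traded for holomorphic derivatives in $\tau$ by a first order identity. The proof does not use the known cases.

Section \ref{Green} constructs the Green currents. Section \ref{Heights} defines the local heights and reduces them to integrals of smooth forms. Section \ref{Whit} relates these integrals to Whittaker functions. Section \ref{Main} contains the two theorems and some examples.

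\section{Green Currents with Coefficients \label{Green}}

We attach to each nonzero vector a Green current with values in the symmetric algebra of $V$.

\subsection{The Variation of Hodge Structure}

Let $\F$ be $\R$ or $\C$, and let $V$ be a right $\F$-vector space with a nondegenerate Hermitian form $h$. Its signature is $(p,2)$ if $\F=\R$ (and then $q=1$), and $(p,q)$ if $\F=\C$. We assume $p,q\geq1$. Put
\[
(x,x')=2\Re h(x,x'),\qquad\kappa=\tfrac12\dim_\R V,
\]
and extend $(\cdot,\cdot)$ bilinearly to $V_\C=V\otimes_\R\C$. Let $G$ be the isometry group of $h$. Let $D$ be the space of maximal negative $\F$-subspaces of $V$, oriented if $\F=\R$. It is a complex manifold of dimension $pq$, on which $G$ acts transitively.

A point $z\in D$ gives a decomposition $V=V_+\oplus V_-$ and a norm $\|x\|_z^2=(x_+,x_+)-(x_-,x_-)$. It also gives a Hodge structure of weight zero: $V^{0,0}=V_+\otimes\C$, while $V^{1,-1}$ and $V^{-1,1}$ are the eigenspaces of the complex structure of $V_-$. The circle which defines this Hodge structure lies in $G$.

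The bundle $\cN=V^{-1,1}=V_\C/F^0$ is holomorphic and Hermitian of rank $q$. We write $c_k$ for the Chern forms of its dual. Each $x\in V$ gives a holomorphic section $s(x)=2\sqrt\pi\,x^{-1,1}$ of $\cN$. Let $\theta:V^{0,0}\to\Omega^1_D\otimes\cN$ be the Kodaira--Spencer map. Then the covariant derivative $\alpha(x)$ of $s(x)$ and the curvature $\Theta$ of $\cN$ satisfy
\begin{equation}
\begin{gathered}
|s(x)|^2=-2\pi(x_-,x_-),\qquad\alpha(x)=-2\sqrt\pi\,\theta(x_+),\\
\Theta=-\sum_k\theta(v_k)\wedge\theta(v_k)^*,
\end{gathered}\label{curv}
\end{equation}
where $(v_k)$ is a real orthonormal basis of $V_+$. The second equality holds because $x$ is flat, and the third is Griffiths' curvature formula. We extend $s$, $\alpha$ and their complex conjugates $\C$-linearly to $V_\C$.

Let $D_x$ be the zero locus of $s(x)$. If $x_1,\ldots,x_k$ are independent over $\F$, then $(s(x_1),\ldots,s(x_k))$ is transverse to the zero section of $\cN^k$. Indeed, at a common zero its derivative is evaluation at the $x_j$ on the tangent space $\mathrm{Hom}_\F(V_+,V_-)$. The common zero locus is empty unless the $x_j$ span a positive definite subspace, and in that case it is the symmetric space of their orthogonal complement.

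We identify $\Sym V_\C$ with the polynomials in a variable $w\in V_\C$, by $v\mapsto(v,w)$. Statements about formal series in $w$, including estimates, are meant separately in each homogeneous degree. Under this identification $(x_+,w)$, $(w_-,w_-)$, and the coefficients of $\alpha(w)$ and $\overline\alpha(w)$ have Hodge type $(0,0)$. The coordinates of $s(w)$ have type $(1,-1)$, and those of $\overline s(w)$ have type $(-1,1)$.

A $(k,l)$-form with coefficients of Hodge type $(n,-n)$ has \emph{total type} $(k+n,l-n)$. Following Deligne, we split the flat differential as $d=d'+d''$, into parts of total types $(1,0)$ and $(0,1)$, and put $d^c=(d'-d'')/4\pi i$. The symbols $\partial$ and $\overline\partial$ refer to the usual splitting of $d$ by the type of the form alone.

\begin{defn}
Let $Z\subseteq D$ be a closed submanifold of codimension $n$, and let $\mathsf e$ be a flat tensor which has type $(0,0)$ along $Z$. A \emph{Green current} for $(Z,\mathsf e)$ is a current $g$ of total type $(n-1,n-1)$ such that $dd^cg+\mathsf e\,\delta_Z$ is smooth.
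\end{defn}

For heights with coefficients on curves, see \cite{Bry} and \cite{L2}.

\subsection{The Shifted Thom Form}

Let $\xi$ be the tautological section on the total space of $\cN$, and write $\alpha=\nabla\xi$. For a parameter $\beta\neq0$ put $\Theta_\beta=\Theta-2\pi i\beta$. The equivariant Thom form of \cite{MQ} and \cite{BGS} is
\begin{equation}
U_\beta=\det\Big(\frac{i\Theta_\beta}{2\pi}\Big)\exp\big(-|\xi|^2-\alpha^*\Theta_\beta^{-1}\alpha\big)=U+\beta U'+\cdots.\label{Thom}
\end{equation}
It is a polynomial in $\beta$, by Jacobi's formula for the minors of an inverse matrix. The forms $U$ and $U'$ have types $(q,q)$ and $(q-1,q-1)$. Each is $e^{-|\xi|^2}$ times a polynomial in $\Theta$, $\alpha$ and $\overline\alpha$, whose degree in $(\alpha,\overline\alpha)$ is at most $2q$ and $2q-2$ respectively. The fiber integral of $U$ is $1$. We write $\iota_\eta$ for contraction with a vertical vector $\eta$.

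\begin{lem}\label{closed}
We have $dU=0$, $\overline\partial U'=2\pi i\,\iota_\xi U$, and $\partial U'=-2\pi i\,\iota_{\overline\xi}U$.
\end{lem}

\begin{proof}
The odd derivation $\nabla-2\pi i\beta(\iota_\xi-\iota_{\overline\xi})$ kills $\Theta$ and acts by
\[
\xi\mapsto\alpha,\qquad\xi^*\mapsto\alpha^*,\qquad\alpha\mapsto\Theta_\beta\xi,\qquad\alpha^*\mapsto-\xi^*\Theta_\beta.
\]
Hence it kills the exponent in \eqref{Thom}, and so it kills $U_\beta$. Now take the coefficients of $1$ and of $\beta$, and separate types.
\end{proof}

Let $\varphi(x)$ and $\nu(x)$ be the pull-backs of $U$ and $U'$ by $s(x)$. The first is the Kudla--Millson form \cite{KM} with the factor $e^{-\pi(x,x)}$ removed (see \cite{GS,Br}). For any smooth function $f$ of $x$ we define formal series in $w$ by Taylor expansion:
\begin{equation}
f(x;w)=e^{(x,w)}f\Big(x-\frac{w}{4\pi}\Big),\qquad f_t(x;w)=f\Big(\sqrt t\,x;\frac{w}{\sqrt t}\Big).\label{shift}
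\end{equation}
For $f=e^{-|s|^2}$, Equation \eqref{curv} gives
\begin{equation}
f_t(x;w)=\exp\Big(-t|s(x)|^2+(x_+,w)+\frac{(w_-,w_-)}{8\pi t}\Big).\label{cancel}
\end{equation}
The term $(x_-,w)$ has canceled, so this series has Hodge type $(0,0)$. The same is therefore true of the coefficients of $\varphi_t(x;w)$ and $\nu_t(x;w)$.

Write $A\preceq A'$ if $|A|\leq C(1+\|x\|_z)^kA'$ for constants $C$ and $k$ independent of $x$, $z$ and $t\geq1$, where $|A|$ is taken in the invariant metrics. Counting degrees in $\alpha$ and using \eqref{cancel}, we find
\begin{equation}
\begin{gathered}
\nu_t(x;w)\preceq t^{q-1}e^{-t|s(x)|^2},\qquad\varphi_t(x;w)\preceq t^qe^{-t|s(x)|^2},\\
\varphi_t(x;w)-e^{(x_+,w)}\varphi(\sqrt t\,x)\preceq t^{q-1}e^{-t|s(x)|^2}.
\end{gathered}\label{bounds}
\end{equation}
For bounded $t$, all derivatives of these forms in $z$ and $t$ are $\preceq e^{-t|s(x)|^2}$.

\begin{prop}\label{trans}
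Let $x\in V$ be nonzero.
\begin{enumerate}[$(i)$]
\item The form $\varphi_t(x;w)$ is closed, and $dd^c\nu_t(x;w)=-t\partial_t\varphi_t(x;w)$.
\item The integral $g(x;w)=\int_1^\infty\nu_t(x;w)\frac{dt}{t}$ converges locally in $L^1$, and
\[
dd^cg(x;w)+e^{(x,w)}\delta_{D_x}=\varphi(x;w).
\]
The same holds on every complex submanifold of $D$ on which $s(x)$ is transverse to the zero section.
\end{enumerate}
\end{prop}

\begin{proof}
The substitution \eqref{shift} commutes with $d$, $\partial$ and $\overline\partial$, so $\varphi_t$ is closed. By rescaling $x$ and $w$, it suffices to prove the rest of $(i)$ at $t=1$.

Let $B(x)[\eta]$ and $\overline B(x)[\overline\eta]$ be the pull-backs by $s(x)$ of $\iota_\eta U$ and $\iota_{\overline\eta}U$. They are forms of types $(q-1,q)$ and $(q,q-1)$. By the homotopy formula, the derivative of $\varphi(x)$ in a direction $v$ is
\begin{equation}
\partial_v\varphi(x)=d\big(B(x)[s(v)]+\overline B(x)[\overline s(v)]\big).\label{homot}
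\end{equation}
Let $B$ and $\overline B$ denote $B(x;w)$ and $\overline B(x;w)$. Their coefficients have Hodge type $(0,0)$ by \eqref{cancel}. Put $w'=w/4\pi$. Lemma \ref{closed} gives
\[
\overline\partial\nu(x;w)=2\pi i\,B[s(x-w')],\qquad\partial\nu(x;w)=-2\pi i\,\overline B[\overline s(x-w')].
\]
The terms $B[s(x)]$ and $\overline B[\overline s(w')]$ have total type $(q-1,q)$, while $B[s(w')]$ and $\overline B[\overline s(x)]$ have total type $(q,q-1)$. Thus
\begin{align*}
d'\nu(x;w)&=-2\pi i\big(\overline B[\overline s(x)]+B[s(w')]\big),\\
d''\nu(x;w)&=2\pi i\big(B[s(x)]+\overline B[\overline s(w')]\big),
\end{align*}
and consequently
\[
d^c\nu(x;w)=-\tfrac12\big(B[s(x+w')]+\overline B[\overline s(x+w')]\big).
\]
On the other hand, $\varphi_t(x;w)=e^{(x,w)}\varphi(\sqrt t\,x-w'/\sqrt t)$, and the argument of $\varphi$ has derivative $\frac12(x+w')$ at $t=1$. Part $(i)$ now follows from \eqref{homot}.

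By transversality, the integral of $e^{-t|s(x)|^2}$ over a compact set is $O(t^{-q})$. So \eqref{bounds} gives the convergence in $(ii)$. Since $U$ is a Thom form, $\varphi(\sqrt t\,x)$ tends to $\delta_{D_x}$ as $t\to\infty$. The last bound in \eqref{bounds} then shows that $\varphi_t(x;w)$ tends to $e^{(x,w)}\delta_{D_x}$. Integrating $(i)$ over $t\geq1$ gives the current equation. This argument uses only transversality, so it applies on submanifolds as well.
\end{proof}

Thus the part of degree $n$ of $g(x;w)$ is a Green current for $(D_x,x^n/n!)$. For $q=1$ it can be read off from
\begin{equation}
g(x;w)=e^{(x_+,w)}\int_1^\infty\exp\Big(-t|s(x)|^2+\frac{(w_-,w_-)}{8\pi t}\Big)\frac{dt}{t},\label{explicit}
\end{equation}
whose constant term is Kudla's Green function.

\section{Local Heights \label{Heights}}

We now form star products of the currents $g(x;w)$ and pair their coefficients. The resulting heights turn out to be integrals of smooth forms.

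\subsection{Definitions}

Fix $r\geq1$ with $rq\leq pq+1$, and a $G$-invariant form $c$ of degree $2(pq+1-rq)$ on $D$. Such a form is closed, and its two bidegrees are equal. Put
\[
\Omega=c_q^{r-1}\wedge c_{q-1}\wedge c,
\]
an invariant form of top degree. We also fix $z_0\in D$ and an invariant volume form $dz$.

Let $\cH$ be the real space of Hermitian $r\times r$ matrices over $\F$, with the measure which is self-dual for $\e(\tr uu')$, where $\e(\zeta)=e^{2\pi i\zeta}$. Put
\[
\rho=\frac{\dim\cH}{r},\qquad\gamma(\lambda)=\int_{T>0}e^{-2\pi\tr T}(\det T)^{\lambda-\rho}\,dT.
\]
The integral converges for $\Re\lambda>\rho-1$, and our assumption on $r$ implies $\kappa\geq\rho$.

Give $X=V^r$ the direct sum of the forms $(\cdot,\cdot)$ and the self-dual measure $dx$. For $x\in X$ put $T(x)=(h(x_j,x_k))\in\cH$. For nonsingular $T$, the fiber $X_T$ of this map is either empty or a single closed $G$-orbit. It carries the invariant measure $\mu_T$ defined by $dx=d\mu_T\,dT$. For $a\in GL_r(\F)$, the map $x\mapsto xa$ has Jacobian $\det(a^*a)^\kappa$, and $T\mapsto a^*Ta$ has Jacobian $\det(a^*a)^\rho$. Hence the measures $|\det T|^{\rho-\kappa}\mu_T$ correspond to one another under $x\mapsto xa$. By Fubini's theorem, all Gaussians are $\mu_T$-integrable for almost every $T$. By this homogeneity they are integrable for every nonsingular $T$.

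Let $x\in X$ have nonsingular $T=T(x)$, and let $\Gamma$ be a torsion-free cocompact lattice in the stabilizer $G_x$. For an invariant top form $\Omega'$, unfolding gives a constant $\vol(\Gamma,\Omega')$ such that
\begin{equation}
\int_{\Gamma\backslash D}f(x,z)\,\Omega'=\vol(\Gamma,\Omega')\,\gamma(\kappa)|\det T|^{\rho-\kappa}\int_{X_T}f(x',z_0)\,d\mu_T(x')\label{voldef}
\end{equation}
for every integrable $G$-invariant function $f$ on $X_T\times D$. This constant is the covolume of $\Gamma$ in $G_x$, suitably normalized. It is linear in $\Omega'$ and does not change when $x$ is replaced by $xa$.

From now on $w=(w_1,\ldots,w_r)$ is a variable in $X_\C$. A polynomial $Q$ on $\cH$ defines a linear functional $\langle\cdot\rangle_Q$ on formal series in $w$, which depends on finitely many degrees and is determined by
\[
\big\langle e^{(x',w)}\big\rangle_Q=Q(T(x'))\qquad(x'\in X).
\]
By classical invariant theory, every $G$-invariant functional on a product $\bigotimes_j\Sym^{n_j}V_\C$ arises in this way. Being $G$-invariant, $\langle\cdot\rangle_Q$ kills all Hodge types other than $(0,0)$. It therefore commutes with $d'$ and $d''$.

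Fix a partition of $\{1,\ldots,r\}$ into consecutive blocks. We call $Q$ \emph{pluriharmonic} if $\langle(w,wu)P\rangle_Q=0$ for every polynomial $P$ and every block diagonal $u\in\cH$. This says that $\langle\cdot\rangle_Q$ factors through the traceless tensors in each block. Equivalently, $Q(T(x))$ is pluriharmonic in each block of vectors.

For $0\leq j\leq r$ put $D_j=D_{x_1}\cap\cdots\cap D_{x_j}$, with $D_0=D$, and
\begin{gather*}
\mathsf e_j=\prod_{k\leq j}e^{(x_k,w_k)},\qquad\varphi_{>j}=\prod_{k>j}\varphi(x_k;w_k),\\
\nu_{>j}=\sum_{l>j}\nu(x_l;w_l)\prod_{k>j,\ k\neq l}\varphi(x_k;w_k).
\end{gather*}
The star product of the currents $g(x_j;w_j)$ is
\begin{equation}
\mathbf g(x;w)=\sum_{j=1}^r\mathsf e_{j-1}\,\delta_{D_{j-1}}\wedge g(x_j;w_j)\wedge\varphi_{>j}.\label{star}
\end{equation}
By Proposition \ref{trans}, it satisfies $dd^c\mathbf g+\mathsf e_r\delta_{D_r}=\varphi_{>0}$. The same construction, applied to one block, gives a Green current for the special cycle of that block. Grouping terms shows that \eqref{star} is also the star product of these Green currents.

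\begin{defn}
Let $Q$ be pluriharmonic, and let $y=aa^*$ with $a\in GL_r(\F)$ block diagonal. The \emph{local height} is
\[
\Ht_\Gamma(x,Q,y)=\int_{\Gamma\backslash D}\big\langle\mathbf g\big(xa;w(a^*)^{-1}\big)\big\rangle_Q\wedge c.
\]
\end{defn}

The parameter $a$ changes the Green currents, but not the cycles of the blocks or their coefficients. Theorem \ref{main} will show that the height depends on $a$ only through $y$. The polynomial $Q_a(T)=Q((a^*)^{-1}Ta^{-1})$ is again pluriharmonic, and
\begin{equation}
\Ht_\Gamma(x,Q,y)=\Ht_\Gamma(xa,Q_a,1).\label{Hthom}
\end{equation}

\subsection{Reduction to Smooth Forms}

\begin{lem}\label{est}
For $1\leq j\leq r$ and $n\geq0$ there is a constant $C$ such that
\[
\int_{\Gamma\backslash D_{j-1}}(1+\|x\|_z)^n\exp\Big(-\sum_{k\geq j}t_k|s(x_k)|^2\Big)\leq C\prod_{k\geq j}t_k^{-q}
\]
for all $t_k\geq1$, the integral being taken with the invariant volume. For $j=1$ the constant is locally uniform under $x\mapsto xa$.
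\end{lem}

\begin{proof}
If $D_{j-1}$ is nonempty, we may project $x_j,\ldots,x_r$ to the orthogonal complement of $x_1,\ldots,x_{j-1}$. The projections again have a nonsingular Gram matrix, and their stabilizer is $G_x$. So it suffices to treat $j=1$, allowing $p=0$.

We first claim that for every unit ball $\mathfrak B\subseteq D$ and every $x'\in X$,
\begin{equation}
\int_{\mathfrak B}\exp\Big(-\sum_k|s(x_k')|^2\Big)dz\leq C|\det T(x')|^{-q}.\label{ball}
\end{equation}
By invariance we may center $\mathfrak B$ at $z_0$. Let $h_0$ be the positive definite form obtained from $h$ by changing its sign on $V_-$. The integrand does not change when $x'$ is multiplied by a unitary matrix. We may thus assume that $x'_k=m_ku_k$, with $m_k>0$ and $(u_k)$ orthonormal for $h_0$. Since $-h_0\leq h\leq h_0$, we have $\prod_km_k^2\geq|\det T(x')|$.

The pairs consisting of an orthonormal tuple $u$ and a point of $\overline{\mathfrak B}$ form a compact set. Near any such pair, those $s(u_k)$ which vanish at the point are part of a coordinate system, and the others are bounded away from zero. In either case the $k$th factor contributes $O(m_k^{-2q})$. This proves \eqref{ball}.

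Now split the exponent in the lemma into two halves, and apply \eqref{ball} to one half, with $x_k'=\sqrt{t_k/2}\,x_k$. Since
\[
\|x\|_z^2=2\tr T+\frac1\pi\sum_k|s(x_k)|^2,
\]
the other half, times $(1+\|x\|_z)^n$, is $O(e^{-\|x\|_z^2})$. The norm $\|x\|_z$ varies by a bounded factor on unit balls. Averaging over the centers of the balls, we bound our integral by a constant times $\prod_kt_k^{-q}\int_{\Gamma\backslash D}e^{-\varepsilon\|x\|_z^2}dz$, for some $\varepsilon>0$. The last integral is finite by \eqref{voldef}. All these bounds are locally uniform under $x\mapsto xa$.
\end{proof}

As in \eqref{shift}, a subscript $t$ indicates the substitution of $(\sqrt t\,x,w/\sqrt t)$ for $(x,w)$. Put
\[
\Psi(t)=\int_{\Gamma\backslash D}\langle\nu_{>0,t}\rangle_Q\wedge c.
\]
By \eqref{bounds} and Lemma \ref{est}, $\Psi(t)=O(1/t)$, locally uniformly under $x\mapsto xa$.

\begin{prop}\label{smooth}
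For $t\geq1$ the integral $H(t)=\int_{\Gamma\backslash D}\langle\mathbf g_t\rangle_Q\wedge c$ converges absolutely, and
\[
H(t)=\int_t^\infty\Psi(t')\frac{dt'}{t'}.
\]
\end{prop}

\begin{proof}
Let $H_j(t)$ be the contribution of the $j$th term of \eqref{star}. We have $g_t=\int_t^\infty\nu_{t'}\frac{dt'}{t'}$. Apply \eqref{bounds} and Lemma \ref{est}, with $t_j=t'$ and $t_k=t$ for $k>j$. This shows that $H_j(t)$ converges absolutely and is $O(1/t)$. It remains to prove that $-tH'(t)=\Psi(t)$.

The same bounds allow differentiation under the integral sign. The forms $\varphi_t$ are closed and of pure total type, so Proposition \ref{trans}$(i)$ gives $-t\partial_t\varphi_{>j,t}=dd^c\nu_{>j,t}$. Therefore
\[
-tH_j'(t)=\int_{\Gamma\backslash D_{j-1}}\Big\langle\mathsf e_{j-1}\big(\nu_t(x_j;w_j)\,\varphi_{>j,t}+g_t(x_j;w_j)\,dd^c\nu_{>j,t}\big)\Big\rangle_Q\wedge c.
\]
On $D_{j-1}$ the tensor $\mathsf e_{j-1}$ is flat of type $(0,0)$. We may thus move $dd^c$ onto $g_t$ and apply Proposition \ref{trans}$(ii)$ on $D_{j-1}$. To justify this, first multiply $\nu_{>j,t}$ by $\chi(\|x\|_z^2/n)$, where $\chi$ has compact support and equals $1$ near $0$. This function has compact support on $\Gamma\backslash D$, because $Gx$ is closed and $\Gamma$ is cocompact in $G_x$. Its first two derivatives are bounded by a polynomial in $\|x\|_z$, uniformly in $n$. By Lemma \ref{est} we may let $n\to\infty$.

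The result is
\[
-tH_j'(t)=A_{j-1}-A_j,\qquad A_j=\int_{\Gamma\backslash D_j}\langle\mathsf e_j\,\nu_{>j,t}\rangle_Q\wedge c.
\]
As $A_0=\Psi(t)$ and $A_r=0$, summing over $j$ finishes the proof.
\end{proof}

\section{Gaussian Integrals and Whittaker Functions \label{Whit}}

By \eqref{voldef}, $\Psi(1)$ is an integral over $X_T$. We compute the Fourier transform of this integral in $T$, and recognize it as coming from a Whittaker function.

\subsection{The Gaussian Integral}

For $u\in\cH$, the operator $x\mapsto xu$ on $X$ is self-adjoint, has trace $2\kappa\tr u$, and satisfies $(x,xu)=2\tr(T(x)u)$. We extend this action $\C$-linearly to an action of $\cH\otimes\C$ on $X_\C$. In particular, the scalar $i$ below is never the one from $\F$. The action is compatible with inverses and with products of the form $u'uu'$.

Work at the point $z_0$. Define a function $\psi$ on $X$ and a constant $C_0$ by
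\[
\nu_{>0}(x;0)\wedge c=\psi(x)\,dz,\qquad\Omega=C_0\,dz.
\]
Then $\nu_{>0}(x;w)\wedge c=\psi(x;w)\,dz$, where \eqref{shift} is now applied on $X$. If $f$ is a polynomial times $\exp(-\sum_j|s(x_j)|^2)$, we put
\[
\cJ f(b)=\int_Xf(x)k_b(x)\,dx,\qquad k_b(x)=e^{\pi i(x,x(b+i))}\qquad(b\in\cH).
\]

\begin{lem}\label{Wick}
We have $\cJ\psi(b)=C_0\det(1-ib)^{-\kappa}\tr\big((1-ib)(1+ib)^{-1}\big)$.
\end{lem}

\begin{proof}
The form $\nu_{>0}(x;0)$ is the coefficient of $\beta$ in the product of the pull-backs of $U_\beta$ by the $s(x_j)$. By \eqref{curv},
\[
e^{-\sum_j|s(x_j)|^2}k_b(x)=e^{-\pi(x_+,x_+(1-ib))}\,e^{\pi(x_-,x_-(1+ib))}.
\]
This complex Gaussian has total mass $\det(1-ib)^{q-\kappa}\det(1+ib)^{-q}$. Let $\mathbb E$ denote the normalized average with respect to it. The covariance of $x_+$ is $\frac1{2\pi}(1-ib)^{-1}$. Thus \eqref{curv} gives
\[
\mathbb E\big[\alpha(x_j)\wedge\alpha(x_k)^*\big]=-2m_{jk}\Theta,
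\]
where $m$ is $(1-ib)^{-1}$ or its transpose. The choice will not matter.

The average of a product of two coordinates of the $\alpha(x_j)$ is zero, and likewise for their conjugates. For $\F=\C$ this follows from invariance under the unit scalars in $\F$. For $\F=\R$ the bundle $\cN$ has rank one, and the average is a multiple of $\sum_k\theta(v_k)\wedge\theta(v_k)=0$.

Let $\boldsymbol\alpha$ be the column of all $rq$ coordinates of the $\alpha(x_j)$. These anticommute, so Wick's formula gives
\[
\mathbb E\exp(-\boldsymbol\alpha^*L\boldsymbol\alpha)=\det\big(1+L\,\mathbb E[\boldsymbol\alpha\wedge\boldsymbol\alpha^*]\big)
\]
for any matrix $L$ of even forms. Take $L=1\otimes\Theta_\beta^{-1}$ and multiply by $\det(i\Theta_\beta/2\pi)^r$. We obtain
\[
\det\Big(\frac{i}{2\pi}\big(1\otimes\Theta_\beta-2m\otimes\Theta\big)\Big)=\det\Big(\beta+Z\otimes\frac{-i\Theta}{2\pi}\Big),\qquad Z=2m-1.
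\]
The coefficient of $\beta$ here is $(\det Z)^q\tr(Z^{-1})\,c_q^{r-1}c_{q-1}$. Up to transposition, $Z=(1+ib)(1-ib)^{-1}$. Multiplying by $c$ and by the total mass gives the formula.
\end{proof}

\subsection{Raising Operators}

Let $\tau\in\cH\otimes\C$ have imaginary part $y>0$, and write $\overline\tau=\tau-2iy$. Let $\cD_Q=Q\big(\frac1{2\pi i}\frac{\partial}{\partial\tau}\big)$ be the holomorphic differential operator with constant coefficients which multiplies $\e(\tr T\tau)$ by $Q(T)$. Put
\begin{gather*}
M=\frac{1+ib}{2},\qquad N=\frac{1-i\tau}{2},\\
F(\tau,b)=\det\big(-i(\tau+b)\big)^{-\kappa}\tr(M^{-1}-N^{-1}).
\end{gather*}
Lemma \ref{Wick} says that $\cJ\psi(b)=C_0F(i,b)$.

\begin{prop}\label{raise}
Let $Q$ be pluriharmonic, and put $\psi_Q(x)=\langle\psi(x;w)\rangle_Q$. Then
\[
\cJ\psi_Q(b)=C_0\,\cD_QF(\tau,b)\big|_{\tau=i}.
\]
\end{prop}

\begin{proof}
Let $A=x-\frac1{4\pi}\nabla$, where $\nabla$ now denotes the gradient on $X$ with respect to $(\cdot,\cdot)$. The components of $A$ commute, and
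\[
f(x;w)=e^{(w,w)/8\pi}e^{(A,w)}f(x).
\]
By pluriharmonicity, the first factor may be dropped inside $\langle\cdot\rangle_Q$. Hence
\begin{equation}
\langle f(x;w)\rangle_Q=Q(T(A))f,\qquad\text{and in particular}\qquad Q(T(A))1=Q(T(x)).\label{QA}
\end{equation}
The operator $Q(T(A))$ is a polynomial in the operators $R_u=\frac12(A,Au)$, for $u\in\cH$.

The transpose of $A$ is $x+\frac1{4\pi}\nabla$, and it sends $k_b$ to $xM\,k_b$. Similarly, $A$ sends $f_\tau(x)=e^{\pi i(x,x(\tau-i))}$ to $xN\,f_\tau$. Applying these operators a second time gives
\[
\cJ(R_uf)=S_u\cJ f,\qquad R_uf_\tau=S_u'f_\tau,
\]
where, in terms of directional derivatives in $b$ and in $\tau$,
\[
S_u=\frac{1}{2\pi i}\partial^{\,b}_{MuM}+\frac{\kappa}{4\pi}\tr(uM),\qquad S_u'=\frac{1}{2\pi i}\partial^{\,\tau}_{NuN}-\frac{\kappa}{4\pi}\tr(uN).
\]

We claim that $S_uF=S_u'F$. We have $-i(\tau+b)=2(N-M)$. So $S_u$ and $S_u'$ multiply the determinant factor of $F$ by
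\[
\frac{\kappa}{4\pi}\tr\big(uM(N-M)^{-1}N\big)\qquad\text{and}\qquad\frac{\kappa}{4\pi}\tr\big(uN(N-M)^{-1}M\big)
\]
respectively. Both are equal to $\frac\kappa{4\pi}\tr\big(u(M^{-1}-N^{-1})^{-1}\big)$. Moreover, the vector fields in $S_u$ and in $S_u'$ both send $\tr(M^{-1}-N^{-1})$ to $-\frac1{4\pi}\tr u$. The claim follows from the Leibniz rule.

Write $Q(T(A))$ as a linear combination of products $R_{u_1}\cdots R_{u_n}$, and let $S'$ be the same combination of the products $S'_{u_n}\cdots S'_{u_1}$. Operators in different variables commute, so that
\[
\cJ\psi_Q(b)=C_0\,(S'F)(i,b),\qquad S'f_\tau=Q(T(A))f_\tau.
\]
At $\tau=i$ we have $f_\tau=1$. By \eqref{QA}, the operators $S'$ and $\cD_Q$ therefore agree at $\tau=i$ on all the exponentials $f_\tau(x)=\e\big(\tr T(x)(\tau-i)\big)$. The matrices $T(x)$ fill a set with nonempty interior in $\cH$. Hence the two operators have the same coefficients at $\tau=i$, as required.
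\end{proof}

\subsection{The Whittaker Function}

For nonsingular $T\in\cH$ and large $\Re\sigma$, put
\[
W^0_T(\tau,\sigma)=\int_\cH\frac{(\det y)^\sigma\,\e(-\tr Tb)\,db}{\det\big(-i(\tau+b)\big)^{\kappa+\sigma}\det\big(i(\overline\tau+b)\big)^\sigma}.
\]
By \cite{Sh} (see also \cite{Wa}), this function extends to an entire function of $\sigma$ which is smooth in $(T,\tau,\sigma)$. Without the character, the integrand is an entire family of tempered functions of $b$. So for every $\sigma$, the function $W^0_T$ is the distributional Fourier transform of that family, restricted to nonsingular $T$. We normalize it, in the spirit of \cite{C}, by
\begin{equation}
W_T(\tau,\sigma)=2^{r\sigma}\gamma(\kappa+\sigma)|\det T|^{\rho-\kappa-\sigma}\,W_T^0(\tau,\sigma),\label{Wdef}
\end{equation}
and write $W_T'$ for its derivative in $\sigma$. By Fourier inversion, $W_T(\tau,0)$ equals $\e(\tr T\tau)$ if $T>0$, and vanishes otherwise. A change of variable gives
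\begin{equation}
W_T(u+a\tau a^*,\sigma)=\e(\tr Tu)\,W_{a^*Ta}(\tau,\sigma)\qquad(u\in\cH,\ a\in GL_r(\F)).\label{Whom}
\end{equation}

\begin{prop}\label{analytic}
Let $Q$ be pluriharmonic, and put $\omega_T(t)=e^{2\pi t\tr T}\,\cD_QW_T'(\tau,0)\big|_{\tau=it}$.
\begin{enumerate}[$(i)$]
\item We have $C_0\,\omega_T'(1)=-\gamma(\kappa)|\det T|^{\rho-\kappa}\int_{X_T}\psi_Q\,d\mu_T$.
\item As $t\to\infty$, the function $T\mapsto\omega_T(t)$ tends to zero as a distribution on the set of nonsingular matrices.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline\partial_1$ be the derivative in $\overline\tau$ in the direction of the identity matrix. By \eqref{Whom}, $\cD_QW_T'(\tau,0)$ is $\e(\tr T\tau)$ times a function of $y$. Hence
\begin{equation}
\overline\partial_1\cD_QW_T'(\tau,0)\big|_{\tau=i}=\frac i2\,\omega_T'(1)\,e^{-2\pi\tr T}.\label{lower}
\end{equation}
The operator $\overline\partial_1$ multiplies the integrand of $W_T^0$ by
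\[
\sigma\tr\big((\overline\tau-\tau)^{-1}-(\overline\tau+b)^{-1}\big).
\]
Because of the factor $\sigma$, the derivative at $\sigma=0$ does not involve the derivative of the normalizing factor in \eqref{Wdef}. As $\cD_Q$ is holomorphic, we may set $\overline\tau=-i$ before applying it. The trace then becomes $\frac1{2i}\tr(M^{-1}-N^{-1})$. So \eqref{lower} is $\frac1{2i}\gamma(\kappa)|\det T|^{\rho-\kappa}$ times the Fourier transform of $\cD_QF(\tau,b)|_{\tau=i}$.

By the definition of $\mu_T$, the Fourier transform of $\cJ\psi_Q$ is $e^{-2\pi\tr T}\int_{X_T}\psi_Q\,d\mu_T$. Proposition \ref{raise} thus gives $(i)$ as an identity of distributions. Both sides are continuous in $T$, the right one by the homogeneity of $\mu_T$ and dominated convergence. So $(i)$ holds pointwise.

For $(ii)$, let $\chi$ be a test function on the nonsingular matrices, and put
\[
\widehat\chi_\sigma(\zeta)=\int_\cH\chi(T)|\det T|^{\rho-\kappa-\sigma}\,\e(-\tr T\zeta)\,dT.
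\]
This function is entire in $\zeta$, and decreases rapidly when $\Im\zeta$ stays bounded. The substitution $\zeta=\tau+b$ shows that $\int_\cH\chi(T)\e(-\tr T\tau)W_T(\tau,\sigma)\,dT$ equals
\begin{equation}
\gamma(\kappa+\sigma)\int_{\Im\zeta=y}\det(-i\zeta)^{-\kappa-\sigma}\,\frac{\det(2y)^\sigma}{\det(2y+i\zeta)^\sigma}\,\widehat\chi_\sigma(\zeta)\,d\zeta.\label{contour}
\end{equation}
The integrand is holomorphic for $0<\Im\zeta<2y$. For $y>1$ we may thus move the contour to $\Im\zeta=1$. At $y=t$ with $t\to\infty$, the fraction tends to $1$, and its derivatives in $y$ of positive order tend to $0$. Each of these functions is bounded by a fixed power of $1+|\zeta|$, uniformly for $\sigma$ near $0$.

With the fraction replaced by $1$, the expression \eqref{contour} equals $\int_{T>0}\chi(T)\,dT$ by Fourier inversion. This does not depend on $\sigma$. By dominated convergence and Cauchy's formula, $\e(-\tr T\tau)W_T'(\tau,0)$ and all its derivatives in $y$ therefore tend to zero as distributions. Finally, $\omega_T(t)$ is a combination of these derivatives, with coefficients that are polynomials in $T$.
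\end{proof}

\section{The Arithmetic Siegel--Weil Formula \label{Main}}

We can now prove the local identity, and then sum it over a Shimura variety.

\subsection{The Local and Global Theorems}

\begin{thm}\label{main}
Let $x\in V^r$ have nonsingular Gram matrix $T$, and let $\Gamma$ be a torsion-free cocompact lattice in $G_x$. For every pluriharmonic $Q$ and every block diagonal $\tau$ with imaginary part $y>0$,
\[
\Ht_\Gamma(x,Q,y)\,\e(\tr T\tau)=\vol(\Gamma,\Omega)\cdot\cD_QW_T'(\tau,0).
\]
\end{thm}

\begin{proof}
Under the substitution $\tau=u+a\tau'a^*$, the operator $\cD_Q$ becomes the operator $\cD_{Q_a}$ in $\tau'$. By \eqref{Hthom} and \eqref{Whom}, we may thus assume that $\tau=i$ and $a=1$. We must show that
\[
\Delta(t)=H(t)-\vol(\Gamma,\Omega)\,\omega_T(t)
\]
vanishes at $t=1$.

Equation \eqref{voldef} and Proposition \ref{analytic}$(i)$ give
\[
\Psi(1)=\vol(\Gamma,dz)\,\gamma(\kappa)|\det T|^{\rho-\kappa}\int_{X_T}\psi_Q\,d\mu_T=-\vol(\Gamma,\Omega)\,\omega_T'(1).
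\]
Applying this to $\sqrt t\,x$ and $Q_{\sqrt t}$, we get $\Psi(t)=-\vol(\Gamma,\Omega)\,t\,\omega_T'(t)$. By Proposition \ref{smooth}, $\Delta(t)$ is therefore independent of $t$.

Now keep $Q$ and $\Gamma$ fixed, and replace $x$ by $xa'$, where $a'$ runs over a local section through $1$ of the map $a'\mapsto(a')^*Ta'$ on $GL_r(\F)$. This makes $\Delta$ a function on a neighborhood of $T$ in $\cH$. It is continuous by Proposition \ref{smooth} and dominated convergence. As $t\to\infty$, the term $H(t)$ tends to zero uniformly on a smaller neighborhood. The other term tends to zero as a distribution, by Proposition \ref{analytic}$(ii)$. Hence $\Delta$ vanishes as a distribution, and by continuity it vanishes at $T$.
\end{proof}

Let $\mathbb K\neq\mathbb Q$ be a totally real field, with finite adeles $\mathbb A_f$. Let $\mathbf V$ be a quadratic space over $\mathbb K$, or a Hermitian space over a CM extension of $\mathbb K$. Assume that $\mathbf V$ becomes $V$ at one real place $v_0$, and is positive definite at the others. Let $\mathbf G$ be $SO(\mathbf V)$ or $U(\mathbf V)$, and let $K\subseteq\mathbf G(\mathbb A_f)$ be a neat compact open subgroup. Then
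\[
\Sh=\mathbf G(\mathbb K)\backslash D\times\mathbf G(\mathbb A_f)/K
\]
is a projective manifold. Fix a $K$-invariant Schwartz function $\phi_f$ on $\mathbf V(\mathbb A_f)^r$.

Let $x\in\mathbf V^r$ have nonsingular Gram matrix $T$. By Witt's theorem, the rational tuples with Gram matrix $T$ form one $\mathbf G(\mathbb K)$-orbit. Sum the currents defining the local heights over this orbit, with weights $\phi_f$, and integrate over $\Sh$. The result is the \emph{archimedean height of index $T$}, which unfolds to the finite sum
\[
\Ht(T,\phi_f,Q,y)=\sum_{g_f\in\mathbf G_x(\mathbb K)\backslash\mathbf G(\mathbb A_f)/K}\phi_f(g_f^{-1}x)\,\Ht_{\Gamma(g_f)}(x,Q,y),
\]
where $\Gamma(g_f)=\mathbf G_x(\mathbb K)\cap g_fKg_f^{-1}$.

Let $E(\boldsymbol\tau,\sigma)$, with $\boldsymbol\tau=(\tau_v)_{v|\infty}$, be the Siegel Eisenstein series of genus $r$ and parallel weight $\kappa$ attached to the following standard sections. At the finite places we take the section defined by $\phi_f$. At every real place we take the section defined by the Gaussian of the positive definite space. We normalize $\sigma$ so that $\sigma=0$ is the Siegel--Weil point and the inducing function contains $\prod_v(\det y_v)^\sigma$. The Fourier coefficient of index $T$ then factors as
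\begin{equation}
E_T(\boldsymbol\tau,\sigma)=b_T(\sigma)\prod_{v|\infty}W_{T_v}(\tau_v,\sigma),\label{factor}
\end{equation}
with $b_T$ independent of $\boldsymbol\tau$. Put $\varepsilon=2$ if $\kappa=\rho$, and $\varepsilon=1$ otherwise.

We use the Siegel--Weil formula for anisotropic spaces with $\kappa\geq\rho$ \cite{We,KR,Sw,I1,I2}. It states that the Eisenstein series attached to a Schwartz function on the adelic points of $\mathbf V^r$ is holomorphic at $\sigma=0$, and that its value there is $\varepsilon$ times the average of the theta series over the isometry group.

\begin{thm}\label{global}
Let $Q$ be pluriharmonic, let $\tau_{v_0}$ be block diagonal with imaginary part $y$, and let $\cD_Q$ act on $\tau_{v_0}$. Put $\mathcal C=(-1)^{rq}\varepsilon^{-1}\int_{\Sh}\Omega$. Then
\[
\Ht(T,\phi_f,Q,y)\prod_{v|\infty}\e(\tr T_v\tau_v)=\mathcal C\,b_T(0)\,\cD_QW'_{T_{v_0}}(\tau_{v_0},0)\prod_{v\neq v_0}W_{T_v}(\tau_v,0).
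\]
If $T_{v_0}$ is not positive definite, the right hand side equals $\mathcal C\,\cD_QE_T'(\boldsymbol\tau,0)$.
\end{thm}

\begin{proof}
For $v\neq v_0$ we have $T_v>0$, so that $W_{T_v}(\tau_v,0)=\e(\tr T_v\tau_v)$. Put
\[
m_T=\sum_{g_f}\phi_f(g_f^{-1}x)\vol(\Gamma(g_f),dz).
\]
By Theorem \ref{main}, the first assertion follows once we show that
\begin{equation}
\varepsilon\,m_T=(-1)^{rq}\,b_T(0)\int_{\Sh}dz.\label{mass}
\end{equation}
Apply the Siegel--Weil formula to the product of $\phi_f$, the Gaussians at $v\neq v_0$, and $\phi_0=e^{-\pi\|\cdot\|^2_{z_0}}$ at $v_0$. We compare the $T$th Fourier coefficients at the identity. Put
\[
I=\gamma(\kappa)|\det T_{v_0}|^{\rho-\kappa}\int_{X_{T_{v_0}}}\phi_0\,d\mu_{T_{v_0}}\cdot\prod_{v\neq v_0}e^{-2\pi\tr T_v}>0.
\]
By \eqref{voldef}, the average of the theta series has coefficient $m_TI/\int_{\Sh}dz$.

The coefficient of the Eisenstein series differs from \eqref{factor} only at $v_0$. There, at $\sigma=0$, the function $\det(1-ib)^{-\kappa}$ is replaced by
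\[
(-1)^{rq}\int_X\phi_0(x')\,\e(\tr T(x')b)\,dx'.
\]
The sign is the ratio between the Weil index of $X$, which has $2rq$ negative directions, and that of the definite space. By Fourier inversion the coefficient is $(-1)^{rq}b_T(0)I$. This proves \eqref{mass}, and also shows that $b_T$ is holomorphic at $0$.

If $T_{v_0}$ is not positive definite, then $W_{T_{v_0}}(\tau_{v_0},0)=0$. Only one term then survives when \eqref{factor} is differentiated at $\sigma=0$, which gives the second assertion.
\end{proof}

\subsection{Examples and Comparison with Earlier Results}

Take $Q=1$ and a single block. For $q=1$ the theorems give the nonsingular part of the formula of \cite{GS}. For $q\geq2$ they extend it to every $r\leq p$. The form $c_q^{r-1}c_{q-1}$ corresponds, up to sign, to a nonzero Schubert class on the compact dual of $D$. Hence $\Omega\neq0$ when $c$ is a power of the K\"ahler form. Although there are many invariant forms $c$ when $q\geq2$, the height depends on $c$ only through $\Omega$.

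With two blocks $x=(x',x'')$, let $[x']$ and $[x'']$ be components of the traceless tensors that Funke and Millson \cite{FM} attach to the two cycles in a given irreducible representation. Their invariant pairing is a pluriharmonic polynomial $Q(T(x))$, so Theorem \ref{main} computes the archimedean pairing of the two cycles. The operators $\cD_Q$, followed by restriction to block diagonal $\tau$, are those of Ibukiyama \cite{Ib}. They produce the vector-valued modular forms used in the doubling method.

For signature $(1,2)$ and $r=2$ one may take
\[
Q(T)=(T_{11}T_{22})^{n/2}\,P_n\Big(\frac{T_{12}}{\sqrt{T_{11}T_{22}}}\Big),
\]
where $P_n$ is the Legendre polynomial. This is the case of CM points with coefficients on a Shimura curve, which is the orthogonal case of \cite{L2}. Liu goes on to compare this pairing with the canonical height pairing, a step which we have not carried out in higher dimension. He also observes that in higher weight the height is no longer invariant under unitary transformations of the vectors. Theorem \ref{main} accounts for this: by \eqref{Whom} the Whittaker function keeps the invariance, and it is only the operator $\cD_Q$ that breaks it.

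\end{document}
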